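# Implosion for the three-dimensional compressible Navier–Stokes equations beyond the Euler regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** For barotropic flow with pressure $\rho^\gamma/\gamma$ and viscosities proportional to $\rho^\delta$, implosion from smooth non-vacuum data was known only for $\delta<1/2$ and $\gamma<1+2/\sqrt3$. We show that neither bound is necessary. For every $\delta\ge0$ and all admissible viscosity coefficients, implosion occurs for all large $\gamma$. For large $\delta$ and sufficiently large bulk viscosity, it occurs for every $\gamma\ge1$. The blow-up profiles are new self-similar solutions in which viscosity is a leading-order term.

## 1. Introduction

On $\Omega=\mathbb R^3$ or $\Omega=(\mathbb R/10\mathbb Z)^3$ we consider

$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\tfrac1\gamma\nabla\rho^\gamma=\operatorname{div}(\rho^\delta\,\mathbb Du).\tag{1.1}$$

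Here $\mathbb Du=a_1(\nabla u+\nabla u^{\top})+a_2(\operatorname{div}u)I$, and $\gamma\ge1$, $\delta\ge0$, $a_1>0$, $2a_1+3a_2\ge0$. Set

$$\kappa=\frac{4\delta a_1}{2a_1+a_2}\in[0,3\delta].$$

The Bresch–Desjardins (BD) relation $a_2=2(\delta-1)a_1$ is the case $\kappa=2$.

### Previous results

For $\delta=0$, Merle, Raphaël, Rodnianski and Szeftel [16] proved implosion for $1<\gamma<1+2/\sqrt3$ outside a countable set. Buckmaster, Cao-Labora and Gómez-Serrano [2] treated $\gamma=7/5$ with density bounded below. Cao-Labora, Gómez-Serrano, Shi and Staffilani [3] removed radial symmetry, and Shao, Wang, Wei and Zhang [17] treated $\gamma=5/3$.

For $\delta>0$ the best result is that of Chen, Liu and Zhu [4]. They prove implosion for $1<\gamma<1+2/\sqrt3$ outside a countable set and $0<\delta<\delta^*(\gamma)$, with an explicit $\delta^*(\gamma)<1/2$. The later extensions to capillary fluids [9] and heat-conducting fluids [8] require $\delta<1/2$ and $\gamma<1+2/\sqrt3$, respectively. All these works treat viscosity as a decaying perturbation of an Euler profile, and this causes the restrictions.

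Under the BD relation, radial solutions are globally regular for $0.68\le\delta<1$, $1<\gamma<6\delta-3$ [5, 14], and for $1<\delta<11.7$, $2\delta-1\le\gamma<3\delta-1$ [11], in the classes considered there. In a ball, vacuum can form on the wall [10].

Lei and Xin [15] identified the scaling for $\delta=0$ and excluded small type I singularities. For the heat-conducting system, see the nonexistence results for backward self-similar solutions in [7].

### The new result

**Definition.** Let $0<p<1/2$, $\Lambda=2+p(\delta-1)$ and $\iota\in\{0,1\}$. A *profile* is a smooth radial pair $R>0$, $U=-v(|y|)\,y$ on $\mathbb R^3$, with $0<v\le1/2$, that solves

$$\begin{aligned}&pR+(y+U)\cdot\nabla R+R\operatorname{div}U=0,\\ &R\big[(\Lambda-1)U+(y+U)\cdot\nabla U\big]+\tfrac\iota\gamma\nabla R^\gamma=\operatorname{div}(R^\delta\mathbb DU)\end{aligned}\tag{1.2}$$

and satisfies, for all $j\ge0$,

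$$R\asymp\langle y\rangle^{-p},\qquad|\nabla^{j+1}\log R|\le C_j\langle y\rangle^{-j-1},\qquad|\nabla^jU|\le C_j\langle y\rangle^{1-\Lambda-j}.\tag{1.3}$$

It is *admissible* if either $\iota=1$ and $p(\gamma+1-2\delta)=2$, or $\iota=0$ and $p(\gamma+1-2\delta)<1$.

**Theorem 1.** For each $D\ge0$ and $\sigma\in(0,2)$ there are constants $\gamma_0(D)$ and $\delta_0(\sigma)$ with the following property. Assume one of:

- **(A)** $\kappa\le D$ and $\gamma\ge\gamma_0(D)(1+\delta)^{10}$.
- **(B)** $\kappa\le2-\sigma$ and $\delta\ge\delta_0(\sigma)$, with $\gamma\ge1$ arbitrary.

Then an admissible profile exists, with $\iota=1$ in case (A). For every $\bar\rho>0$ and every small $T>0$, there are data with $\inf\rho_0>0$ and $(\rho_0-\bar\rho,u_0)\in C_c^\infty$ whose solution of (1.1) is smooth on $[0,T)$ and implodes at time $T$. More precisely, with $\ell=(\Lambda(T-t))^{1/\Lambda}$,

$$\ell^p\rho(t,\ell y)\to R(y),\qquad\ell^{\Lambda-1}u(t,\ell y)\to U(y)\qquad\text{in }C^2_{\rm loc}\text{ as }t\to T,\tag{1.4}$$

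$$\rho(t,x)\asymp(\ell+\min\{|x|,1\})^{-p}.\tag{1.5}$$

In particular, $\rho(t,0)\to\infty$, and $\sup_{|x|\le b}|u(t,x)|\to\infty$ for every $b>0$. The implosion is stable with finite codimension under non-radial perturbations, in the sense of Proposition 5. On $\mathbb R^3$ the data can be taken radial.

The following consequences are new.

1. **Every viscosity law in (1.1) admits implosion for all large $\gamma$.** Take $D=3\delta$ in (A). This includes constant viscosity, the shallow-water viscosity $\delta=1$, $a_2=0$, and all admissible BD laws. In particular, some upper bound on $\gamma$ is necessary in the three-dimensional theorem of [14].
2. **Some viscosity laws admit implosion for every $\gamma\ge1$**, with no exceptional set. By (B), it suffices that $\delta\ge\delta_0(1)$ and $a_2\ge4\delta a_1$.
3. **System (1.1) has exact backward self-similar blow-up.** In case (A), $(\ell^{-p}R(x/\ell),\ell^{1-\Lambda}U(x/\ell))$ is a smooth solution that decays at infinity. Its central density is $c(T-t)^{-1/(\gamma-\delta)}$.

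The constants $\gamma_0$ and $\delta_0$ are large and are not computed. The new parameter region is disjoint from that of [4], and the region between the two remains open.

### Method

Our profiles describe a converging viscous front followed by a nearly incompressible shell. They are motivated by Rayleigh's cavity collapse and Hunter's compressible version of it [12]. We construct them by a Ważewski-type shooting argument, using a variable modelled on the BD effective velocity [1].

The localization in §5 follows the general scheme of [2, 3, 16]: damping at high order, finitely many unstable modes, and Brouwer's theorem. Here the linearized operator also contains the viscosity. Besides textbook facts, we use only standard local well-posedness and the spectral theorem for quasi-compact semigroups. Both are stated in §5.

## 2. The profile equations

Let $\nu>0$. The change $(R,U)\mapsto(cR(y/b),bU(y/b))$ with $b^2=\nu c^{\delta-1}$ multiplies $(a_1,a_2)$ by $\nu$. Here $c=1$ if $\iota=0$, and $c^{\gamma-\delta}=\nu$ if $\iota=1$, in which case we will have $\gamma>\delta$. In §§2–4 we may therefore assume $2a_1+a_2=1$. For radial fields,

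$$\operatorname{div}(R^\delta\mathbb DU)=\nabla(R^\delta\operatorname{div}U)+4a_1v\nabla R^\delta.$$

Let $\xi=|y|$, and let a prime denote $\xi\,d/d\xi$. Define

$$h=1-v,\quad\theta=-\operatorname{div}U,\quad G=\frac{R'}R,\quad\varepsilon=\frac{R^{\delta-1}}{\xi^2},\quad z=\frac{\iota R^{\gamma-1}}{\xi^2},\quad\chi=\varepsilon G,\quad w=v-\chi.$$

These definitions and the mass equation give

$$v'=\theta-3v,\qquad\theta=p+hG,\qquad\varepsilon'=(\delta-1)\chi-2\varepsilon,\qquad z'=((\gamma-1)G-2)z.\tag{2.1}$$

The momentum equation divided by $R\xi$ reads

$$-v(\Lambda-v)-hv'+zG=-\varepsilon\theta'-\chi(\delta\theta-\kappa v).$$

With $Q(v)=p(1-v)-v(3-\Lambda-2v)$, this becomes

$$\begin{aligned}\varepsilon\theta'&=h\theta-v(3-\Lambda-2v)-zG-\chi(\delta\theta-\kappa v)\\&=Q(v)+(h^2-z-\varepsilon\delta\theta+\varepsilon\kappa v)G.\end{aligned}\tag{2.2}$$

Differentiating $\varepsilon\theta=p\varepsilon+h\chi$ gives $\varepsilon\theta'=h\chi'+\chi(\Lambda+v-\delta\theta)$. Hence (2.2) is equivalent to

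$$hw'=-mw+(2-\kappa)v^2+zG,\qquad m=\Lambda+(1-\kappa)v.\tag{2.3}$$

**Solutions regular at the origin.** Assume $m>0$ at $v=p/3$, as will be the case below. Given $R_0>0$, write $X=\xi^2$ and $R=R_0(1+XB)$. The equations become the smooth autonomous system

$$\begin{aligned}X'&=2X,&v'&=p-3v+hXR^{1-\delta}\chi,\\hw'&=-mw+(2-\kappa)v^2+\iota R^{\gamma-\delta}\chi,\qquad&B'&=-2B+R^{2-\delta}\chi/R_0.\end{aligned}$$

It has an equilibrium with $X=0$, $v=p/3$ and $\chi=v(\Lambda-v)/(m+\iota R_0^{\gamma-\delta})>0$. The linearization is triangular, with eigenvalues

$$2,\qquad-3,\qquad-(m+\iota R_0^{\gamma-\delta})/h,\qquad-2.$$

The unstable manifold is therefore a smooth graph over $X$. It gives a solution of (1.2), smooth in $|y|^2$, with $R(0)=R_0$. This solution depends continuously on $(R_0,p)$. It continues as long as $v$, $w$, $1/h$ and $\log R$ stay bounded. We write $\bar v(\xi)=\max_{[0,\xi]}v$.

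**Lemma 2.** Suppose this solution is global with $0<v\le1/2$. Suppose also that $\theta$ is bounded and $\varepsilon+z=O(\xi^{-c})$ at infinity for some $c>0$. If $\iota=1$, assume $p(\gamma+1-2\delta)=2$. Then (1.3) holds.

*Proof.* The function $G$ is bounded, so $\chi=O(\varepsilon)$. Rewrite (2.3) as

$$hw'=-(\Lambda-v)w+(2-\kappa)v\chi+zG.$$

Since $(\Lambda-v)/h\ge\Lambda$, both $w$ and $v=w+\chi$ decay like a power of $\xi$. The identity $(\log(Rh\xi^p))'=(3-p)v/h$ then gives $R\asymp\xi^{-p}$. Thus $\varepsilon\asymp\xi^{-\Lambda}$ and $z=O(\xi^{-2\Lambda})$. The source in the equation for $w$ is now $O(\xi^{-\Lambda-c'})$ for some $c'>0$. Hence $w,v=O(\varepsilon)$.

We show by induction that $\theta^{(j)}=O(\varepsilon)$. Assume this for all orders below $j$. By (2.1), the derivatives of $v,z,\varepsilon$ up to order $j$ are $O(\varepsilon)$. Also $\theta^{(j)}$ is bounded: by hypothesis if $j=0$, and otherwise by differentiating (2.2) $j-1$ times.

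The right side of (2.2) is $\theta$ plus a smooth function of $(\theta,v,z,\varepsilon)$ that vanishes when $v=z=\varepsilon=0$. Differentiating $j$ times therefore gives

$$\varepsilon\theta^{(j+1)}=\theta^{(j)}+F_j,\qquad F_j=O(\varepsilon).$$

Since $\theta^{(j)}$ is bounded, integration from infinity yields $|\theta^{(j)}(\xi)|\le\sup_{[\xi,\infty)}|F_j|=O(\varepsilon)$. Thus every $G^{(j)}$ is bounded and every $v^{(j)}$ is $O(\xi^{-\Lambda})$, which proves (1.3). ∎

## 3. Exact profiles for large $\gamma$

**Proposition 3.** Under (A), an admissible profile with $\iota=1$ exists.

*Proof.* Take $p=2/(\gamma+1-2\delta)$. Constants depend only on $D$, and $o(\cdot)$ refers to $\gamma_0\to\infty$, uniformly in the other parameters. Thus $p\to0$, $p\gamma\to2$, $\Lambda\to2$ and $1+\delta\le p^{-1/10}$. We shoot with

$$R_0=e^{-\beta},\qquad p^{1/3}\le\beta\le p^{1/5}.$$

Note that $\delta\beta=o(1)$ and $p(1+\delta)=o(\beta)$.

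Define $E=R\xi^2(hw-z/\gamma)$. Since $(R\xi^2h)'=R\xi^2(2-p+v)$, equation (2.3) gives

$$E'=R\xi^2(2v^2-\kappa v\chi-p\delta w),\qquad E(0)=-R_0^\gamma/\gamma.\tag{3.1}$$

**Step 1: the core.** Let $(0,\xi_1)$ be the maximal interval on which $G>0$, $R<e^\beta$ and $\xi<1/p$. There $v'=p-3v+hG$ gives

$$p/3\le v\le p/3+\log(R/R_0)\le3\beta.$$

So $h$, $R$, $R^\delta$ and $\varepsilon\xi^2$ are $1+o(1)$, and $m=2+o(1)$.

Integrating (2.3) from the origin gives $w\ge-C\bar v^2$. Since $w<v$, we get $|w|\le\bar v$ and $0<\chi\le2\bar v$. Hence $|E'|\le C\beta\xi^2\bar v$, and integration yields

$$hw=\Pi+O(\beta\bar v),\qquad\Pi:=\frac{R^\gamma-R_0^\gamma}{\gamma R\xi^2}.\tag{3.2}$$

In particular $\Pi\le C\beta$, so $\log R\le Cp\log(1/p)=o(\beta)$. The solution thus extends past $\xi_1$, and $R(\xi_1)<e^\beta$.

Fix $A\ge10$. For $\xi\le\min\{A,\xi_1\}$ we have $v'\le G\le3\xi^2\bar v$. Gronwall's inequality gives $\bar v\le C_Ap$ and $\log(R/R_0)\le C_Ap\xi^2$. Therefore $R\le e^{-\beta/2}$ and

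$$\Pi\le R^{\gamma-1}\xi^{-2}\log(R/R_0)=o(p).$$

By (3.2), $w=o(p)$, so $\chi\ge p/4$. Consequently $\xi_1>A$ for large $\gamma_0$, and $v\le C_Ap$ on $[0,A]$.

**Step 2: the front.** Let $[10,\xi_0]$ be the largest such subinterval of $[10,\xi_1]$ on which $\Pi\le v/2$. At $\xi=10$ we have $\bar v\le Cv$. As long as this holds, (3.2) gives

$$v'=p-3v+\varepsilon^{-1}\big(hv-\Pi+O(\beta\bar v)\big)\ge\xi^2v/3.$$

So $v$ increases, and $\bar v\le Cv$ persists. It follows that $\xi_0^2\le C\log(1/p)$ and that $0<G\le2v'$ on $[10,\xi_0]$. Hence $\xi_0<\xi_1$ and $\Pi(\xi_0)=v(\xi_0)/2\ge p/6$.

The last inequality forces $R(\xi_0)>1$. Thus $\log R$ increases by at least $\beta-Cp$ on $[10,\xi_0]$, and $G\le2v'$ gives $v(\xi_0)\ge\beta/3$. By Step 1, $\xi_0\to\infty$. Also $z(\xi_0)\ge\gamma\Pi(\xi_0)\ge\gamma\beta/6\to\infty$.

On $[\xi_0,\min\{e\xi_0,\xi_1\}]$ we have $z'\ge-2z$ and $v'\ge-3v$. So $z\ge3$ and $v\ge c\beta$ there, and (2.2) gives

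$$\varepsilon\theta'\le-c\beta-(\theta-p).$$

Here $\varepsilon\le2\xi_0^{-2}$, and initially $\theta-p\le C\beta\xi_0^2$. Hence $\theta$ reaches $p$ before $\log(\xi/\xi_0)$ exceeds $C\xi_0^{-2}\log\xi_0=o(1)$. We conclude that

$$\theta(\xi_1)=p,\qquad\theta'(\xi_1)<0,\qquad v_1:=v(\xi_1)\asymp\beta.$$

In particular, $\xi_1$ depends continuously on $\beta$.

Now integrate (3.1) up to $\xi_1$. Since $R\xi^2\chi=R^\delta G$ and $\int_0^{\xi_1}G\,d\xi/\xi\le2\beta$, the $\kappa$ term contributes $O(\beta^2)$. The $p\delta$ term contributes $o(\beta^2\xi_1^2)$, and $E(0)=o(\beta^2)$. As $\xi_1\to\infty$, we obtain

$$-o(\beta^2\xi_1^2)\le E(\xi_1)\le C\beta^2\xi_1^2.\tag{3.3}$$

**Step 3: the strip $0<\theta<p$.** The solution enters this strip at $\xi_1$. Put $s=\log(\xi/\xi_1)$. Until the first exit, $-2p<G<0$, and so

$$v_1e^{-3s}\le v\le v_1e^{-3s}+\frac p3,\qquad\frac{\varepsilon'}\varepsilon=-2+o(1),\qquad z'\le-2z,\qquad\varepsilon=o(1),\qquad\chi=o(p).\tag{3.4}$$

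If the solution never exits, Lemma 2 completes the proof. We check that both kinds of exit are transversal.

At an *upper exit*, where $\theta=p$, we have $\varepsilon\theta'=Q(v)\ge0$. In particular $v\le2p$. If $\theta'=0$, then $v=(1+o(1))p$ and $G=G'=0$, so

$$\varepsilon\theta''=\frac{dQ}{dv}(v)\,(p-3v)>0.$$

This is impossible at a first exit.

At a *lower exit*, where $\theta=0$, we have

$$h\varepsilon\theta'=pz-bv\le0,\qquad b=h(3-\Lambda-2v)+p\kappa\varepsilon=1+o(1).\tag{3.5}$$

There $z'=(-4+o(1))z$, $v'=-3v$ and $b'=o(1)$. If $\theta'=0$, then $h\varepsilon\theta''=(pz-bv)'=-(1+o(1))v<0$. This is again impossible at a first exit.

The sets of $\beta$ giving an upper exit and a lower exit are therefore relatively open and disjoint.

**Step 4: the endpoints.** Define $S$ by $v_1e^{-3S}=10p$, so that $e^S\asymp(\beta/p)^{1/3}$. Up to the first exit, and for $s\le S+2$, we have $R=1+o(1)$ and $v\ge cp$. By (3.1) and (3.4),

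$$E=E(\xi_1)+2\int_0^sR\xi^2v^2\,ds+o(\beta^2\xi_1^2+p\xi^2).\tag{3.6}$$

The integral is at most $C(\beta^2\xi_1^2+p^2\xi^2)$. For $s\ge1$ it is at least $c\beta^2\xi_1^2$.

*Let $\beta=p^{1/5}$.* An upper exit requires $v\le2p$, so it can occur only after $s=S$. If the solution reaches $s=S$, then $E\le R\xi^2hw\le Cp\xi^2$ there. By (3.3) and (3.6),

$$\beta^2\le Cpe^{2S}\le Cp^{1/3}\beta^{2/3}.$$

This says $\beta\le Cp^{1/4}$, which is false. So a lower exit occurs.

*Let $\beta=p^{1/3}$.* For $s\le S+2$ we have $\xi^2v\ge c\xi_1^2p^{1/3}\beta^{2/3}$, which is much larger than $\beta^2\xi_1^2$. Hence (3.6) gives $E=o(\xi^2v)$, that is,

$$pz=(2+o(1))v.\tag{3.7}$$

By (3.5), no lower exit occurs for $s\le S+2$.

Suppose that no upper exit occurs there either. By (3.4) and (3.7), $z$ decreases from a value in $(19,22)$ at $s=S$ to a value below $1$ at $s=S+2$. While $1\le z\le5/4$, equations (2.1) and (3.7) give

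$$(\log z-2v/p)'=6v/p-4+o(1)=3z-4+o(1)<0.$$

But $\log z-2v/p=\log z-z+o(1)$, and $\log\frac54-\frac54<-1$. This is a contradiction, so an upper exit occurs.

By connectedness, some intermediate $\beta$ gives no exit. ∎

## 4. Pressureless profiles for large $\delta$

**Proposition 4.** Suppose $\kappa\le2-\sigma$ and $N=\delta-1$ is large in terms of $\sigma$. Then there is a profile with $\iota=0$ and $p\le\exp(-\exp N^{3/5})$.

*Proof.* Now $z=0$. Constants depend only on $\sigma$, and $o(\cdot)$ refers to $N\to\infty$. Take $R_0=1$ and shoot in $p$:

$$p=e^{-L},\qquad L=e^{N\beta},\qquad N^{-2/5}\le\beta\le N^{-3/10}.$$

Then $p$ is smaller than any fixed power of $1/N$. Steps 1 and 2 use the bootstrap assumptions

$$w<v/2,\qquad0<v<3\beta,\tag{4.1}$$

which hold at the origin. They imply $G>0$ and $p/3\le v\le p/3+\log R$. Since $2-\kappa>0$, equation (2.3) gives $0<w\le C\bar v^2$. Hence also $v'\le G\le\xi^2v$.

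**Step 1: the front.** For $\xi\le10$ we have $v\asymp p$, $w=O(p^2)$ and $\log R=O(p)$. So $\varepsilon(10)=\frac1{100}+o(1)$.

Continue while (4.1) holds and $\varepsilon\le1/10$. As long as $\bar v\le Cv$, we have $w=o(v)$ and $G=(1-o(1))v/\varepsilon$. Therefore

$$v'\ge G/2,\qquad v'\ge v/(2\varepsilon)\ge5v.$$

Thus $\bar v\le Cv$ persists, and $\frac12\log R-Cp\le v\le\log R+p$.

While $v\le1/N$ we have $R^N\le C$, so $v'\ge c\xi^2v$. This can last only for $\xi^2\le CL$. Afterwards $v'\ge5v$, so $\xi^2\le CN^2L$ throughout the stage. Since $R^N\le\xi^2/10$, we get $v\le2\beta$. So (4.1) holds with room to spare, and the stage ends at a point $\xi_0$ where $\varepsilon=1/10$.

There $R^N\ge10$, so $v\ge1/N$. The bound $v'\le\xi^2v$ then gives $\xi_0^2\ge L$. Hence $\log R(\xi_0)=\beta+O(N^{-1}\log N)$ and

$$\beta/3\le v_0:=v(\xi_0)\le2\beta.$$

Since $\varepsilon'=N\chi-2\varepsilon>0$ at $\xi_0$, this point depends continuously on $\beta$.

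**Step 2: the incompressible shell.** Put $s=\log(\xi/\xi_0)$, and define $s_1$ by $v_0e^{-3s_1}=1/(10N)$. Then $e^{s_1}\asymp(N\beta)^{1/3}$. From (2.1) and (2.3),

$$(\varepsilon e^{2s})'=N\chi e^{2s},\qquad(\log(ve^{3s}))'=\frac\theta v=\frac pv+\frac h\varepsilon\Big(1-\frac wv\Big),\tag{4.2}$$

$$(we^{2s})'=O(v+Np)\,we^{2s}+(2-\kappa)h^{-1}v^2e^{2s}.\tag{4.3}$$

For $0\le s\le s_1$, assumption (4.1) gives $\chi\ge v/2\ge v_0e^{-3s}/2$. Therefore

$$\varepsilon e^{2s}\ge\frac1{10}+\frac{Nv_0}2(1-e^{-s}),\qquad\int_0^s\frac{ds}\varepsilon\le C\,\frac{\log N+e^{2s_1}}{N\beta}=o(1).$$

So $v=(1+o(1))v_0e^{-3s}$. By (4.3), $w\le C\beta^2e^{-2s}$. Since $2-\kappa\ge\sigma$, we also have $w\ge c\beta^2e^{-2s}$ for $s\ge1$.

In particular $w/v\le C\beta(N\beta)^{1/3}=o(1)$, so (4.1) holds up to $s_1$. At $s_1$ we have $\varepsilon\asymp N\beta e^{-2s_1}\to\infty$, and hence $0<\theta=o(v)$.

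**Step 3: the sector $0<\theta<2v$.** We now drop (4.1) and follow the solution from $s_1$ until it leaves this sector. Inside the sector, $-3v<v'<-v$ and $v\le1/(9N)$. If the solution never leaves, then $G\to-p$ and Lemma 2 applies.

By (2.2), on the boundary $\theta=0$,

$$\varepsilon\theta'=-v(3-\Lambda-2v)-p\kappa\varepsilon v/h<0.$$

On the boundary $\theta=2v$ we have $\chi\le2\varepsilon v/h$, so

$$\varepsilon(\theta-2v)'=v\big[\Lambda-1+2\varepsilon-(2\delta-\kappa)\chi\big]>0.$$

Both exits are transversal. They therefore define disjoint, relatively open sets of $\beta$.

**Step 4: the endpoints.** Define $S$ by $e^{2S}=N\beta$. Up to the exit, and for $s_1\le s\le2S$, we have $v\ge N^{-4}$ and $|G|\le3v$. Moreover,

$$\int_{s_1}^sv\,ds\le\frac1N,\qquad\int_{s_1}^sv^2e^{2s}\,ds\le2Se^{2s_1}N^{-2}=o(\beta^2).$$

Using $(\log(\varepsilon e^{2s}))'=NG$ and (4.3), we obtain

$$\varepsilon\asymp e^{2(S-s)},\qquad w\asymp\beta^2e^{-2s}.$$

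Fix a constant $K$ for which these bounds give $\varepsilon\ge1$ for $s\le S-K$ and $\varepsilon\le1/4$ at $s=S+K$. For $s\le S+K$, (4.2) gives $v\asymp\beta e^{-3s}$. Hence

$$w/v\asymp N^{1/2}\beta^{3/2}e^{s-S}.$$

*Let $\beta=N^{-2/5}$.* Then $w/v=o(1)$ for $s\le S+K$. By (4.2), $\theta$ stays positive there, and $\theta/v$ would exceed $2$ at $s=S+K$. So the exit is through $\theta=2v$.

*Let $\beta=N^{-3/10}$.* By (4.2), $\theta/v\le1+o(1)$ for $s\le S-K$. At $s=S-K$ we would have $\varepsilon\asymp1$ and $w/v\to\infty$, and hence $\theta<0$. So the exit is through $\theta=0$.

By connectedness, some intermediate $\beta$ gives no exit. ∎

## 5. From a profile to an imploding solution

Fix an admissible profile. Constants may now depend on this profile and on all parameters.

### 5.1. Setup

Place the blow-up time at $t=0$. Put $\ell=(-\Lambda t)^{1/\Lambda}$ and $\tau=-\log\ell$, so that $dt=\ell^\Lambda d\tau$. For $Z=(q,u)$ with $q=\log\rho$, system (1.1) is

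$$\partial_tZ+\mathcal N(Z)=-(1-\iota)\big(0,e^{(\gamma-1)q}\nabla q\big),$$

where

$$\mathcal N(Z)=\Big(u\cdot\nabla q+\operatorname{div}u,\ \ u\cdot\nabla u+\iota e^{(\gamma-1)q}\nabla q-e^{(\delta-1)q}(\operatorname{div}\mathbb Du+\delta\,\mathbb Du\,\nabla q)\Big).$$

We use the standard local theory for hyperbolic–parabolic systems [13]. Data in $(\log\bar\rho,0)+H^\infty$ have a unique smooth solution in this class. It continues while the $H^3$ norm of $Z-(\log\bar\rho,0)$ stays bounded, and it depends continuously on the data. The system linearized about a smooth background in this class is also solvable in $H^\infty$.

By (1.2), the pair

$$Z^s=\big(\log R(x/\ell)-p\log\ell,\ \ell^{1-\Lambda}U(x/\ell)\big)$$

solves $\partial_tZ^s+\mathcal N(Z^s)=0$. Choose a smooth radial cutoff $0\le\zeta\le1$ that equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. Set

$$Z^a=(q^a,u^a)=\zeta Z^s+(1-\zeta)(\log\bar\rho,0).$$

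By (1.3), the residual $\partial_tZ^a+\mathcal N(Z^a)$ is bounded in every $C^j$, uniformly as $\ell\to0$. It is supported in $1\le|x|\le2$.

For a large constant $M$, define

$$r_0^2=\ell^2+\zeta|x|^2+1-\zeta,\qquad r=r_0e^{M\ell/r_0},\qquad\omega=\ell^{1-\Lambda}/r.$$

Then $\ell\le r\asymp\ell+\min\{|x|,1\}$, $\ r^{-\Lambda}\le\omega$, and $|\partial_t\log r|\le C\omega$.

Write $b\in\mathcal S^a$ if $|\nabla^jb|\le C_jr^{a-j}$ for all $j$, uniformly in $\ell$. By (1.3),

$$r\in\mathcal S^1,\qquad\nabla q^a\in\mathcal S^{-1},\qquad u^a\in\mathcal S^{1-\Lambda},\qquad e^{q^a}\asymp r^{-p}.$$

Let $D_t=\partial_t+u^a\cdot\nabla$. For $M$ large and then $\ell$ small,

$$D_t\log r+\|\nabla u^a\|_{\rm op}\le-\omega/4.\tag{5.1}$$

To see this for $|x|\le1$, put $y=x/\ell$. Since $1/2\le h\le1$,

$$\ell^\Lambda D_t\log r=-1+\frac{h|y|^2}{\langle y\rangle^2}\Big(1-\frac M{\langle y\rangle}\Big)\le-\frac1{\langle y\rangle^2}-\frac{M|y|^2}{2\langle y\rangle^3}.$$

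Also $\ell^\Lambda\nabla u^a=\nabla U(y)=O(\langle y\rangle^{-1})$ and $\nabla U(0)=-\frac p3I$. The first term on the right gives (5.1) near $y=0$, and the second gives it elsewhere. For $|x|\ge1$, we have $\partial_t\log r\le-M\omega/2$ with $\omega\to\infty$, while the other terms in (5.1) stay bounded.

For a perturbation $f=(\phi,\psi)$, put

$$\Phi_j=r^j|\nabla^j\phi|,\qquad\Psi_j=r^{j+\Lambda-1}|\nabla^j\psi|,\qquad|f|_n^2=\sum_{j\le n}(\Phi_j^2+\Psi_j^2),\qquad d\mu_\eta=r^{-3-\eta}dx,$$

$$\mathcal E_{n,\eta}=\int(|f|_0^2+\Phi_n^2+\Psi_n^2)\,d\mu_\eta,\qquad\mathcal D_{n,\eta}=\int(\omega|f|_n^2+r^{-\Lambda}\Psi_{n+1}^2)\,d\mu_\eta.$$

Let $\langle\cdot,\cdot\rangle_{n,\eta}$ be the inner product associated with $\mathcal E_{n,\eta}$.

Since $|\nabla r|\le C$, we can cover $\Omega$, with bounded overlap, by balls $B=B(x_i,c\,r(x_i))$ on which $r\asymp r(x_i)$. After rescaling, the Sobolev, interpolation and Moser inequalities hold on these balls with uniform constants. In particular, $\mathcal E_{n,\eta}\asymp\int|f|_n^2\,d\mu_\eta$ and $\sup|f|_{n-2}^2\le C\mathcal E_{n,0}$.

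We write $f^\sharp(y)=(\phi,\ell^{\Lambda-1}\psi)(\ell y)$, and denote the inverse operation by $\flat$.

**Proposition 5.** There are an integer $k$, a number $\alpha>0$ and a finite-dimensional space $W\subset C_c^\infty(\mathbb R^3;\mathbb R^4)$ with the following property. Let $T$ be small, and let $f_*\in H^\infty$ satisfy $\mathcal E_{k,0}(f_*)\le\alpha^4$ at $t=-T$. Then, for some $\varphi\in W$, the solution with

$$Z(-T)=Z^a(-T)+f_*+\varphi^\flat$$

is smooth on $[-T,0)$. After translating time by $T$, it satisfies (1.4) and (1.5).

### 5.2. The linear estimate

The linearization $\mathcal A=D\mathcal N(Z^a)$ has the form

$$\begin{aligned}\mathcal A_1f&=u^a\cdot\nabla\phi+\operatorname{div}\psi+\psi\cdot\nabla q^a,\\\mathcal A_2f&=-b\operatorname{div}\mathbb D\psi+B_1\nabla\psi+B_0\psi+K_1\nabla\phi+K_0\phi.\end{aligned}$$

Here $b\in\mathcal S^{2-\Lambda}$, $b\asymp r^{2-\Lambda}$, $B_j\in\mathcal S^{j-\Lambda}$ and $K_j\in\mathcal S^{j+1-2\Lambda}$. When $\iota=1$, this uses $p(\gamma-1)=2\Lambda-2$.

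**Lemma 6.** Let $\eta\in\mathbb R$ and $n\ge n_0(\eta)$. Every $H^\infty$ solution of $\partial_tf+\mathcal Af=F$ satisfies

$$\frac d{dt}\mathcal E_{n,\eta}+c\,\mathcal D_{n,\eta}\le C\int\omega|f|_0^2\,d\mu_\eta+2\langle F,f\rangle_{n,\eta},$$

with constants independent of small $\ell$. The same holds for Schwartz solutions on $\mathbb R^3$ when $\zeta\equiv1$.

*Proof.* The forcing contributes exactly the last term, so we omit it. Constants $c_*,C_*$ are independent of $n$. Put $\mathcal R=|f|_{n-1}+\Psi_n$. Differentiating the equations gives

$$|D_t\nabla^n\phi|\le n\|\nabla u^a\|_{\rm op}|\nabla^n\phi|+r^{-n-\Lambda}\big(\sqrt3\,\Psi_{n+1}+C_n\mathcal R\big),$$

$$\partial_t\nabla^n\psi=b\operatorname{div}\mathbb D\nabla^n\psi-K_1\nabla\nabla^n\phi+O\big(C_nr^{1-2\Lambda-n}(\Psi_{n+1}+\Phi_n+\mathcal R)\big).$$

Test these with $r^{2n-3-\eta}\nabla^n\phi$ and $r^{2n+2\Lambda-5-\eta}\nabla^n\psi$, respectively. Integrate by parts in the transport term, the viscous term and the $K_1$ term. The viscous term is coercive because $a_1>0$ and $a_1+a_2>0$. By (5.1),

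$$\begin{aligned}\frac d{dt}\int(\Phi_n^2+\Psi_n^2)\,d\mu_\eta\le{}&\Big(C_*-\frac n2\Big)\int\omega(\Phi_n^2+\Psi_n^2)\,d\mu_\eta\\&+\int r^{-\Lambda}\Big[-c_*\Psi_{n+1}^2+C_*\Phi_n\Psi_{n+1}+C_n\mathcal R(\mathcal R+\Phi_n+\Psi_{n+1})\Big]d\mu_\eta.\end{aligned}$$

Since $r^{-\Lambda}\le\omega$, the term $C_*\Phi_n\Psi_{n+1}$ is absorbed once $n$ is large. At order zero, the equations give directly

$$\frac d{dt}\int|f|_0^2\,d\mu_\eta\le C\int\omega|f|_2^2\,d\mu_\eta.$$

Finally, for any $\lambda>0$, interpolation on the balls $B$ gives

$$\int(\omega|f|_{n-1}^2+r^{-\Lambda}\Psi_n^2)\,d\mu_\eta\le\lambda\mathcal D_{n,\eta}+C_\lambda\int\omega|f|_0^2\,d\mu_\eta.$$

Together with Young's inequality, this absorbs the remaining terms. ∎

### 5.3. The semigroup

Fix $n\ge\max\{4,n_0(0),n_0(1)\}$. When $\zeta\equiv1$, the equation $\partial_tf+\mathcal Af=F$ becomes

$$\partial_\tau f^\sharp=\mathcal Lf^\sharp+\ell^\Lambda F^\sharp,$$

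where $\mathcal L$ is independent of $\tau$. In that case the norms

$$\|f^\sharp\|_X^2=\ell\,\mathcal E_{n,1}(f),\qquad\|f^\sharp\|_Y^2=\ell^2\int|f|_0^2\,d\mu_2$$

are also independent of $\tau$. Let $X$ and $Y$ be the corresponding completions of $C_c^\infty$. The embedding $X\subset Y$ is compact, by Rellich's theorem and the extra decay of the weight in $Y$.

To construct the flow of $\mathcal L$, take $g_0\in C_c^\infty$. Solve the homogeneous linear problem *with* the cutoff $\zeta$, starting from $f^\sharp(\tau_0)=g_0$. Since $\ell^\Lambda\omega\le1$, Lemma 6 bounds $\ell^\eta\mathcal E_{j,\eta}$ for every $\eta$ and all large $j$. These bounds hold on bounded intervals of $\tau-\tau_0$, uniformly in $\tau_0$.

As $\tau_0\to\infty$, the region where $\zeta=1$ exhausts $y$-space. By the Arzelà–Ascoli theorem we obtain a Schwartz solution of $\partial_\tau g=\mathcal Lg$ with $g(0)=g_0$. By Lemma 6, every Schwartz solution satisfies

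$$\frac d{d\tau}\|g\|_X^2\le-\|g\|_X^2+C\|g\|_Y^2.$$

Such solutions are therefore unique. By density they define a strongly continuous semigroup $e^{\tau\mathcal L}$ on $X$, and

$$\|e^{\mathcal L}g\|_X^2\le e^{-1}\|g\|_X^2+C\int_0^1\|e^{\tau\mathcal L}g\|_Y^2\,d\tau.$$

Along a weakly null sequence in $X$, the integral tends to zero by compactness and dominated convergence. Since $X$ is a Hilbert space, the distance from $e^{\mathcal L}$ to the compact operators is at most $e^{-1/2}<1$. Thus the semigroup is quasi-compact.

By [6, Theorem V.3.7], the spectrum of its generator in $\{\operatorname{Re}\ge0\}$ consists of finitely many eigenvalues of finite multiplicity. Moreover, the associated spectral projection $P$ satisfies

$$\|e^{\tau\mathcal L}(I-P)\|\le Ce^{-2\nu\tau}\qquad\text{for some }0<\nu\le1/2.\tag{5.2}$$

The projection $P$ is real. Using the real Jordan form, choose a Euclidean norm on $PX$ such that

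$$(\mathcal La,a)\ge-\tfrac\nu2|a|^2\qquad(a\in PX).\tag{5.3}$$

By density, we can choose $W\subset C_c^\infty$ such that $P:W\to PX$ is an isomorphism.

### 5.4. Nonlinear estimates

Let $k=n+2$ and $f=Z-Z^a$. Write $\mathcal E=\mathcal E_{k,0}(f)$ and $\mathcal D=\mathcal D_{k,0}(f)$. Assume $\mathcal E\le\alpha$, with $\alpha$ small. We have $\partial_tf+\mathcal Af=J-\mathcal Q$, where

$$\mathcal Q=\mathcal N(Z^a+f)-\mathcal N(Z^a)-\mathcal Af,$$

$$J=-\partial_tZ^a-\mathcal N(Z^a)-(1-\iota)\big(0,e^{(\gamma-1)q}\nabla q\big).$$

Here $\mathcal Q_1=\psi\cdot\nabla\phi$. Each term of $r^{2\Lambda-1}\mathcal Q_2$ is a product of a coefficient in $\mathcal S^0$, a smooth function of $\phi$, and at least two factors among $\phi$, $r\nabla\phi$ and $r^{j+\Lambda-1}\nabla^j\psi$ with $j\le2$.

On a ball $B$ of the covering, write $[f]_j^2=\int_B|f|_j^2\,d\mu_0$. The Moser product inequality gives

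$$[r^\Lambda\mathcal Q]_j\le C[f]_4\big([f]_{j+1}+\|\Psi_{j+2}\|_{L^2(B,\mu_0)}\big),\qquad j\le k-1.\tag{5.4}$$

If $\iota=0$, then $e^{(\gamma-1)q^a}\in\mathcal S^{2-2\Lambda+\vartheta}$, where $\vartheta=2-p(\gamma+1-2\delta)>1$. Also $\nabla q^a$ is supported in $|x|\le2$, and $\int_{|x|\le2}r^{2\vartheta-5}dx\le C$. Together with the bound on the residual, this gives in both cases

$$\int r^{2\Lambda-2}|J|_{k-1}^2\,d\mu_0\le C.\tag{5.5}$$

We now estimate the pairing in Lemma 6. For second components, one integration by parts gives

$$|\langle(0,F_2),f\rangle_{k,0}|\le C\mathcal D^{1/2}\Big(\int r^\Lambda|(0,F_2)|_{k-1}^2\,d\mu_0\Big)^{1/2}.$$

For $F_2=\mathcal Q_2$, this is at most $C\alpha^{1/2}\mathcal D$ by (5.4). For $F_2=J_2$, it is at most $C(\ell^{1-\Lambda}\mathcal D)^{1/2}$, by (5.5) and $r^{2-\Lambda}\le C\ell^{1-\Lambda}$.

The pairing with $J_1$ is bounded by a constant. In the pairing with $\mathcal Q_1$, integrate $\nabla^k\phi\cdot(\psi\cdot\nabla)\nabla^k\phi$ by parts and apply the Moser commutator inequality on each ball. This gives the bound $C\alpha^{1/2}\mathcal D$.

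Put $g=(\zeta(2x)f)^\sharp$. Since $r\asymp1$ for $|x|\ge1/2$,

$$\ell\int|f|_n^2\,d\mu_1\le C\|g\|_X^2+C\ell.\tag{5.6}$$

For small $\alpha$, Lemma 6 therefore yields

$$\frac{d\mathcal E}{d\tau}\le C\|g\|_X^2+C\ell.\tag{5.7}$$

On the support of $\zeta(2x)$ we have $\zeta=1$. Hence

$$\partial_\tau g=\mathcal Lg+H,\qquad H=\ell^\Lambda\big(\zeta(2x)(J-\mathcal Q)+[\mathcal A,\zeta(2x)]f\big)^\sharp.$$

We bound the three contributions to $\|H\|_X^2$, using $\ell\le r$.

- By (5.4) with $j=n$, the term $\mathcal Q$ contributes at most $C\alpha\,\ell\int|f|_4^2\,d\mu_1$.
- By (5.5), the term $J$ contributes at most $C\ell^2$.
- The commutator has order one and is supported where $r\asymp1$. It contributes at most $C\ell^2$.

With (5.6), this proves

$$\|H\|_X\le C\alpha^{1/2}\|g\|_X+C\ell^{1/2}.\tag{5.8}$$

### 5.5. Proof of Proposition 5

Let $\tau_0$ correspond to $t=-T$. Take $T$ so small that $\ell(-T)\le\alpha^4$ and that $\varphi^\flat$ is supported in $|x|\le1/2$ for all $\varphi\in W$.

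For each $a\in PX$ with $|a|\le\alpha$, there is a unique $\varphi\in W$ for which $Pg(\tau_0)=a$. It depends continuously on $a$, and $\mathcal E(\tau_0)+\|g(\tau_0)\|_X^2\le C\alpha^2$.

Put $\lambda(\tau)=\alpha e^{-\nu(\tau-\tau_0)}$, so that $\ell^{1/2}\le\alpha\lambda$. Consider an interval starting at $\tau_0$ on which

$$\mathcal E\le\alpha,\qquad|Pg|\le\lambda.\tag{5.9}$$

Duhamel's formula for $(I-P)g$, with (5.2) and (5.8), gives

$$\sup\frac{\|g\|_X}\lambda\le C+C\alpha^{1/2}\sup\frac{\|g\|_X}\lambda.$$

Thus $\|g\|_X\le C\lambda$ and $\|H\|_X\le C\alpha^{1/2}\lambda$. Then (5.7) gives $\mathcal E\le C\alpha^2<\alpha/2$. So the solution continues, and (5.9) can fail only through $|Pg|=\lambda$. At such a time, (5.3) gives

$$\frac12\frac d{d\tau}\frac{|Pg|^2}{\lambda^2}\ge\frac\nu2-C\alpha^{1/2}>0.$$

Suppose every $a$ leads to such an exit. By transversality, the exit time is continuous in $a$, and it equals $\tau_0$ when $|a|=\alpha$. The value of $\alpha Pg/\lambda$ at the exit time is then a retraction of the ball $\{|a|\le\alpha\}$ onto its boundary. This contradicts Brouwer's theorem. If $P=0$, no exit is possible in the first place.

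Hence (5.9) holds for all $\tau\ge\tau_0$ for some $a$. For this solution $\|g\|_X\to0$, which gives (1.4) because $n\ge4$. Also $\sup|\phi|\le C\alpha$, which gives (1.5). ∎

## 6. Proof of Theorem 1

In case (A), Proposition 3 gives an admissible profile.

In case (B), if $\gamma\ge\gamma_0(2)(1+\delta)^{10}$, use Proposition 3 with $D=2$. Otherwise use Proposition 4. Its profile is admissible when $\delta_0(\sigma)$ is large, because

$$p(\gamma+1-2\delta)\le\gamma_0(2)(1+\delta)^{10}\exp\big(-\exp\,(\delta-1)^{3/5}\big)<1.$$

Now apply Proposition 5 with $f_*=0$ and translate time. The data are smooth, have positive density, and equal $(\bar\rho,0)$ for $|x|\ge2$. Since $p>0$, $\Lambda>1$, $R(0)>0$ and $U\not\equiv0$, (1.4) gives the blow-up of the density and the velocity.

On $\mathbb R^3$, every construction in §5 preserves radial symmetry. Carrying it out in the radial subspace of $X$ gives radial data. ∎
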